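\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{\it Remark}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\def\pp{{\bf P}}
\def\ee{{\bf E}}
\def\dd{{\rm d}}
\def\NR{\mathbb{R}}
\def\NZ{\mathbb{Z}}
\def\e{\varepsilon}
\def\TT{\mathsf{T}}
\def\LL{\mathscr{L}}
\def\ZZ{\mathcal{Z}}
\def\fn{\mathfrak{n}}
\def\fm{\mathfrak{m}}
\def\fS{\mathfrak{S}}
\def\eop{\hfill\rule{6pt}{6pt}\medskip}
\begin{document}
\title{Universality of the narrow wedge solution of the KPZ equation\\
for gradient lattice gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Exclusion processes on $\NZ$ with speed change of gradient type and a weak drive are started from the step configuration. It is shown that, if the flux is strictly concave, the height function converges along every characteristic of the rarefaction fan to the narrow wedge solution of the KPZ equation. No duality, exact Cole-Hopf transform or monotonicity is assumed. The diffusivity may depend on the density and the flux need not be quadratic. The proof rests on a pathwise integration by parts inequality which takes the place of stationarity.
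\end{abstract}

\noindent
{\large KEY WORDS}\hspace{0.4cm}
KPZ equation, weak universality, interacting particle system, step initial condition, Boltzmann-Gibbs principle

\vspace{10pt}\noindent
{\it Mathematics Subject Classification}: Primary 60K35; Secondary 60H15

\section{Motivation and Summary}

Consider the KPZ equation on the real line,
\begin{equation}\label{kpz}
\frac{\partial}{\partial t}h=D\,\frac{\partial^2}{\partial u^2}h
+D\Big(\frac{\partial}{\partial u}h\Big)^2+\Gamma\,\frac{\partial^2B}{\partial t\partial u},
\end{equation}
where $B$ is a Brownian sheet. Its Cole-Hopf solution is the logarithm of the solution of a stochastic heat equation. The weak universality conjecture asserts that (\ref{kpz}) describes the fluctuations of essentially every weakly asymmetric conservative particle system in one dimension.

Bertini and Giacomin \cite{BG} proved this for simple exclusion, where G\"artner's transform \cite{G} linearises the dynamics exactly. Assing \cite{A} and Gon\c{c}alves and Jara \cite{GJ} looked for formulations of the equation that can be verified from estimates alone. Their estimates need a stationary process, and \cite{A} leaves other initial conditions as an open problem. Together with the uniqueness theorem of Gubinelli and Perkowski \cite{GP}, the work \cite{GJ} settles the conjecture in equilibrium for exclusion processes with speed change of gradient type.

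The best known initial condition is as far from equilibrium as possible. It is the step, with all sites to the left of the origin occupied and all others empty. For simple exclusion it leads to the narrow wedge solution of (\ref{kpz}), whose one-point law was found in \cite{ACQ,SS}. This limit has been extended to other models with an exact transform, for example in \cite{CST}, and by Dembo and Tsai \cite{DT} to certain exclusion processes with jumps of length at most three.

The most general results out of equilibrium are due to Yang. The paper \cite{Y1} treats longer jumps on $\NZ$ for near-stationary data and postpones the narrow wedge. The papers \cite{Y2,Y3} treat simple exclusion on a torus with a speed change in a lower order part of the drift. The papers \cite{Y4,Y5} treat Ginzburg-Landau models in infinite volume, including wedge-type data, for initial laws with a controlled density with respect to an invariant measure. No result for the step seems to be available when the speed change is of order one.

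There are two obstacles. The law of the process is singular with respect to every Bernoulli measure, and there is no comparison principle to fall back on. Moreover, all densities between $0$ and $1$ are present at all times, whereas an exponential transform can be tuned to only one of them.

This paper proves the conjecture for the step, for all finite range gradient rates with a strictly concave flux $F$. The class contains the models of \cite{GJ} that have such a flux. Let $\e$ be the asymmetry and let $N(\tau,x)$ be the number of particles to the right of $x$ at time $\tau$. Theorem \ref{main} says that for every density $\rho\in(0,1)$, with $\tau=\e^{-4}t$ and $x=\e F'(\rho)\tau+\e^{-2}u$,
$$-\lambda\e\,\big[N(\tau,x)+\rho x-\e F(\rho)\tau\big]-\log(\e\,\fm_\rho)
\;\Longrightarrow\;h(t,u)+\frac{\Gamma^4t}{48D},$$
where $h$ is the narrow wedge solution. The constants $\lambda,D,\Gamma$ are the usual equilibrium ones. The constant $\fm_\rho$ is of a different kind. It is produced in an initial layer of duration $\e^{-2}$ and depends on the diffusivity and the flux at all densities.

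The proof has three ingredients. First, the gradient condition makes the counting measure an eigenmeasure of the dynamics. By concavity of $F$, the process is confined to a set of configurations whose entropy exceeds the amount dictated by the eigenvalue by only about $\e^{-1}$. This gives an integration by parts inequality along typical paths (Proposition \ref{ibp}).

Second, the error terms of an approximate Cole-Hopf transform $Z$ are estimated through a discrete version of the inequality $\int e^hh'^4\le9\int e^hh''^2$, compare \cite{LV}. It needs an upper bound on $Z$ only. So it remains useful where the density is far from $\rho$ (Proposition \ref{bg}).

Third, these estimates just fail on the length scale $\e^{-1}$. On that scale the height follows a viscous conservation law (Proposition \ref{hydro}), and a one-sided bound of Oleinik type closes the argument.

Approximate Cole-Hopf transforms combined with Boltzmann-Gibbs estimates are taken from \cite{DT,Y1,Y2}. The Feynman-Kac bound and the one-block estimate are classical, see \cite{KL}, and the choice of reference measure follows the relative entropy method \cite{Yau}. The replacement over many scales comes from \cite{GJ} and the use of explicit flows from \cite{JM}. Non-gradient rates, non-concave fluxes and other initial conditions are not treated here.

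\section{Notation and Results}

Configurations are denoted by $\eta\in\{0,1\}^\NZ$, and $\eta^{x,x+1}$ is $\eta$ with the values at $x$ and $x+1$ exchanged. For a local function $V$, write $V_x$ for its translate by $x$ and $\bar V(r)$ for its mean under the Bernoulli product measure of density $r$. Put $\chi(r)=r(1-r)$.

Fix local functions $c>0$ and $b$ which do not depend on $\eta_0,\eta_1$ and satisfy the {\it gradient condition}
$$c\,(\eta_0-\eta_1)=\omega_0-\omega_1,\qquad b\,(\eta_0-\eta_1)=\omega^b_0-\omega^b_1$$
for some local functions $\omega,\omega^b$. For small $\e>0$ let $\eta(\tau)$ be the process with generator
$$\LL f(\eta)=\sum_{x\in\NZ}\big[c_x+\e b_x(\eta_x-\eta_{x+1})\big]\big[f(\eta^{x,x+1})-f(\eta)\big],$$
started from the step $\eta_x(0)={\bf 1}_{\{x\le0\}}$. The function $N(\tau,x)=\sum_{y>x}\eta_y(\tau)$ is extended to real $x$ by linear interpolation. It is a function of $\eta(\tau)$, and $N(\tau,x)\ge x^-=\max(-x,0)$.

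Let $\Phi=\bar\omega$ and $\Psi=\bar\omega^b$. Denote by $\ee_{r',r}$ the product measure with density $r'$ on the sites $x\le0$ and $r$ on the others. Under this measure $c_x(\eta_x-\eta_{x+1})$ has mean zero unless $x=0$, and the same holds for $b$. Summing over $x$ gives
\begin{equation}\label{twodens}
(r'-r)\,\ee_{r',r}c=\Phi(r')-\Phi(r),\qquad(r'-r)\,\ee_{r',r}b=\Psi(r')-\Psi(r).
\end{equation}
In particular $\Phi'=\bar c>0$ and $\Psi'=\bar b$. The {\it flux} is $F=2\chi\Psi'$, the mean of $b(\eta_0-\eta_1)^2$. The only further assumption is
\begin{equation}\label{concave}
F''<0\quad\mbox{on }[0,1].
\end{equation}
It holds for $b=1$ and any $c$. It also holds for $b=c=1+a(\eta_{-1}+\eta_2)$ with $-1/4<a<1/2$, which is the standard example in the class of \cite{GJ}.

Fix $\rho\in(0,1)$ and set
$$D=\Phi'(\rho),\qquad\lambda=-\frac{F''(\rho)}{2D},\qquad\Gamma=\lambda\sqrt{2\chi(\rho)D},\qquad v=\e F'(\rho).$$
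Let $p_t(u)=(4\pi Dt)^{-1/2}e^{-u^2/4Dt}$.

\begin{defi}\rm
Let $\ZZ$ be the unique continuous adapted solution of
\begin{equation}\label{she}
\ZZ(t,u)=p_t(u)+\Gamma\int_0^t\!\!\int_\NR p_{t-t'}(u-u')\ZZ(t',u')\,B(\dd t',\dd u'),\quad t>0,
\end{equation}
such that $\sup_u\ee(\ZZ(t,u)-p_t(u))^2\le Ct^{-1/2}$ on bounded time intervals. It is strictly positive, see \cite{M,ACQ}, and $\log\ZZ$ is the {\it narrow wedge solution} of (\ref{kpz}).
\end{defi}

On the scales $\tau=\e^{-2}s$, $x=\e^{-1}\xi$ the relevant equation is deterministic:
\begin{equation}\label{pde}
\partial_s\fn=-\partial_\xi\Phi(\varrho)+F(\varrho),\qquad\varrho=-\partial_\xi\fn .
\end{equation}
It is uniformly parabolic. For data with slopes in $[-1,0]$ it has a unique solution with slopes in $[-1,0]$, which is smooth for $s>0$ and obeys the comparison principle \cite{LSU}. So its semigroup $\fS_s$ is a contraction in the supremum norm.

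\begin{lemma}\label{pdelem}
\begin{itemize}
\item[(i)] Every such solution satisfies $\partial_\xi^2\fn\le C/s$.
\item[(ii)] Let $\fn(0,\xi)=\xi^-$, $g=-\lambda(\fn+\rho\xi-F(\rho)s)$ and $\fm(s)=\int_\NR e^{g(s,\xi)}\dd\xi$. Then
$$\fm_\rho=\lim_{s\to\infty}\fm(s)$$
exists in $(0,\infty)$, and $e^{g(s,\xi)}\le Cs^{-1/2}$.
\end{itemize}
\end{lemma}

Fix $T>0$ and put $\TT=\e^{-4}T$ and $\kappa=1/250$. Constants may depend on $b,c,\rho,T$. The notation $A\lesssim A'$ means $A\le C|\log\e|^CA'$. An event holds {\it whp} if its probability tends to one as $\e\downarrow0$. A family is {\it polynomial} if it has at most $\e^{-C}$ members.

An {\it admissible field} is a family of deterministic measurable functions $G_y(\tau,\eta)$, $y\in\NZ$, such that $G_y(\tau,\eta^{y,y+1})=G_y(\tau,\eta)$ and $\sum_yG_y^2$ is bounded in $\tau$ for each $\eta$. Along the path of the process define
$$I(G)=\int_0^\TT\sum_yG_y\,(\eta_y-\eta_{y+1})\,\dd\tau,\qquad
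\|G\|_p^p=\int_0^\TT\sum_y|G_y|^p\,\dd\tau .$$
The following proposition is the basis of all later estimates. Its proof, like those of the next three statements, is in Section \ref{proofs}.

\begin{prop}\label{ibp}
Given a polynomial family of admissible fields, whp every member with $\|G\|_2\le\e^{-100}$ satisfies
$$|I(G)|\lesssim\e^{-1/2}\big(\|G\|_2+\e^{100}\big).$$
\end{prop}

\begin{prop}\label{hydro}
Let $n(s,\xi)=\e N(\e^{-2}s,\e^{-1}\xi)$. Whp, for all integers $s'\ge0$ and all $s\in[s',\e^2\TT]$,
$$\|n(s)-\fS_{s-s'}n(s')\|_\infty\le C(1+s-s')\,\e^{1/18}.$$
\end{prop}

Next, let $\theta=\lambda\e$, and define $\rho_\pm$ by $\frac{\rho_\pm}{1-\rho_\pm}=e^{\pm\theta/2}\frac{\rho}{1-\rho}$. Put
$$\mathsf a=\log(1-\rho_-+\rho_-e^\theta),\qquad\gamma=2\e\big(\Psi(\rho_+)-\Psi(\rho_-)\big),$$
and define the approximate Cole-Hopf transform
$$Z_x(\tau)=\frac{\e}{\fm_\rho}\exp\big(-\theta N(\tau,x)-\mathsf ax+\gamma\tau\big).$$
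With $\vartheta=(e^\theta-1)e^{-\mathsf a}$ one has the exact relation
\begin{equation}\label{grad}
Z_{x+1}-Z_x=\vartheta Z_x(\eta_{x+1}-\rho_-).
\end{equation}
Fix a large integer $m$, depending only on the ranges of $b,c,\omega$. Say that $V$ {\it has order} $i$ if it depends only on $\eta_1,\dots,\eta_m$, is bounded uniformly in $\e$, and $\bar V$ vanishes at least to order $i$ at $\rho_-$.

\begin{lemma}\label{ch}
There are constants $D_\e=D+O(\e^2)$ and $v_\e=v+O(\e^3)$, a fixed integer $j$, and functions $V^{(2)},V^{(3)}$ of orders $2$ and $3$ such that
\begin{align*}
\dd Z_x={}&\Big[D_\e(Z_{x+1}-2Z_x+Z_{x-1})-\frac{v_\e}2(Z_{x+1}-Z_{x-1})\Big]\dd\tau+\dd M_x\\
&+\Big[\e^2(ZV^{(3)})_{x-j}+\e(ZV^{(2)})_{x-j+1}-\e(ZV^{(2)})_{x-j}\Big]\dd\tau .
\end{align*}
The $M_x$ are orthogonal martingales with jumps of size $O(\e)Z_x$, and
$$\dd\langle M_x\rangle=(1+O(\e))\,\theta^2Z_x^2\,c_x(\eta_x-\eta_{x+1})^2\,\dd\tau.$$
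\end{lemma}

The error terms are controlled by a Boltzmann-Gibbs principle of third order. Put $\tau_1=\e^{-2-8\kappa}$.

\begin{prop}\label{bg}
Let $\tau_1\le\Theta\le C\TT$ and let $J\subseteq[0,\TT]$ be an interval of length at most $\Theta$. Let $w>0$ and $\psi$ be bounded deterministic functions on $J\times\NZ$ with
$$|\psi_x|\le w_x,\qquad|\psi_{x+1}-\psi_x|+|w_{x+1}-w_x|\le C\Theta^{-1/2}w_x,$$
and let $V$ have order $i\in\{1,2,3\}$. The following holds whp, simultaneously for any polynomial family of such data. If
\begin{equation}\label{apriori}
\sum_xw_xZ_x\le1\quad\mbox{and}\quad\sup_xw_xZ_x\le\Theta^{-1/2}\qquad\mbox{a.e. on }J,
\end{equation}
then
$$\Big|\int_J\sum_x\psi_xZ_xV_x\,\dd\tau\Big|\lesssim\e^{\kappa/2}\,\Theta\,(\e^2\Theta)^{-(i-1)/2}.$$
\end{prop}

These results lead to the main theorem.

\begin{theo}\label{main}
Assume the gradient condition and (\ref{concave}), and fix $\rho\in(0,1)$. For $\tau=\e^{-4}t$ and $x=\e F'(\rho)\tau+\e^{-2}u$ define
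$$h_\e(t,u)=-\lambda\e\big[N(\tau,x)+\rho x-\e F(\rho)\tau\big]-\log(\e\,\fm_\rho).$$
Then, as $\e\downarrow0$, the field $h_\e$ converges in law, locally uniformly on $(0,\infty)\times\NR$, to
$$\log\ZZ(t,u)+\frac{\Gamma^4t}{48D}.$$
\end{theo}

\begin{rem}\rm
\begin{itemize}
\item[(i)] In particular, up to the scaling fixed by $D$ and $\Gamma$, the one-point law of the current converges to the crossover distribution of \cite{ACQ,SS} for all these models. Differentiating in $u$ shows that the density fluctuation field converges to the corresponding Cole-Hopf solution of the conservative KPZ equation.
\item[(ii)] For $b=c=1$ the function $e^g$ solves a linear heat equation, so $\fm(s)$ is constant and $\fm_\rho=1/(2\chi(\rho))$. This recovers the centring of \cite{ACQ}, including the term $t/24$. In general $e^g$ solves no linear equation, and the rate of change of $\fm$ is given by (\ref{mprime}).
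\end{itemize}
\end{rem}

\section{Proofs}\label{proofs}

Some notation for block averages is needed first. Given a reference density $r$, put
$$S_\ell=\eta_1+\dots+\eta_\ell,\qquad z_\ell=S_\ell/\ell-r,\qquad\hat z_\ell=|z_\ell|+\ell^{-1/2}.$$
For a function $V$ of $\eta_1,\dots,\eta_\ell$, let $V^{[\ell]}$ be its average over all permutations of these sites. Let $U^{\ell,k}$ be this average for $V=(\eta_1-r)\cdots(\eta_k-r)$.

A {\it flow} on $\ell$ sites is a sum $\sum_{y=1}^{\ell-1}g_y\,(\eta_y-\eta_{y+1})$, where $g_y$ depends on $\eta_1,\dots,\eta_\ell$ and is invariant under the exchange of $\eta_y$ and $\eta_{y+1}$. Its {\it size} is the function $\max_y|g_y|$. Lemma \ref{can} in the Appendix lists the flows that will be used.

Let $X=\lceil\e^{-5}\rceil$. Let $\mathcal X_0$ be the finite set of configurations that are reachable from the step and agree with it outside $[-X/2,X/2]$. Let $\mathcal G$ be the event that the process stays in $\mathcal X_0$ up to time $\TT$. The rightmost particle and the leftmost hole move at bounded rates, so $\mathcal G$ holds whp.

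\begin{lemma}\label{fk}
Put $\alpha=2\e(\Psi(1)-\Psi(0))$. Let $\nu>0$ be a function on $\mathcal X_0$ with $\sum\nu\le1$, and set $\mathcal H=-\log\nu(\eta(\TT))-\alpha\TT$. There is a constant $C_0$ such that every admissible $G$ satisfies
$$\pp\Big(\mathcal G\cap\big\{I(G)>C_0\|G\|_2^2+\tfrac12\mathcal H+\e^{-1}\big\}\Big)\le e^{-1/\e}.$$
\end{lemma}
{\it Proof}. Use the counting measure on the reachable configurations. For finitely supported $f$ the gradient condition gives
$$\sum_\eta\LL f(\eta)=-2\e\sum_\eta f(\eta)\sum_yb_y(\eta_y-\eta_{y+1})=-\alpha\sum_\eta f(\eta).$$
Apply this to $f^2$ and put $d_y=\sum_\eta(f(\eta^{y,y+1})-f(\eta))^2$. The rates are bounded below, so $\langle f,\LL f\rangle\le-\frac\alpha2\|f\|^2-c_0\sum_yd_y$ for some $c_0>0$. By the invariance of $G_y$,
$$\sum_\eta G_y(\eta_y-\eta_{y+1})f^2=\frac12\sum_\eta G_y(\eta_y-\eta_{y+1})\big(f(\eta)^2-f(\eta^{y,y+1})^2\big)\le c_0d_y+C_0\sum_\eta G_y^2f^2 .$$
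Hence the potential $\mathcal V=\sum_y[G_y(\eta_y-\eta_{y+1})-C_0G_y^2]$ satisfies $\langle f,(\LL+\mathcal V)f\rangle\le-\frac\alpha2\|f\|^2$.

Now solve the backward equation for $\LL+\mathcal V$ on $\mathcal X_0$, with zero values outside and terminal value $\sqrt\nu$. At time zero the solution has $\ell^2$-norm at most $e^{-\alpha\TT/2}$, and this bounds its value at the step. By the Feynman-Kac formula,
$\ee[\exp(I(G)-C_0\|G\|_2^2-\mathcal H/2);\mathcal G]\le1$. Markov's inequality finishes the proof.\eop

\noindent{\bf Proof of Proposition \ref{ibp}.}
It suffices to find $\nu$ such that $\mathcal H\lesssim\e^{-1}$ whp. One then applies Lemma \ref{fk} to the fields $\pm2^kG$ with $|k|\le200\log_2(1/\e)$, and chooses $2^k$ closest to $\e^{-1/2}/(\|G\|_2+\e^{100})$.

Let $\varphi=\frac12\cosh^{-2}$ and $R=R_\tau=(\tau+\e^{-2})^{1/2}$. For $r\in[\e^6,1-\e^6]$ put
$$\xi=\frac{x-\e F'(r)\tau}{R},\qquad\psi^r=\frac{\varphi(\xi)}R,\qquad
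A^r(\tau)=\int_\NR\psi^r\,\big(N(\tau,x)+rx\big)\,\dd x-\e F(r)\tau .$$
Let $\mu(\dd r)=\dd r/\chi(r)$ on this interval. Its total mass is $O(|\log\e|)$.

\smallskip\noindent{\it Step 1: choice of $\nu$.}
Let $N^*(x)=\max_r(\e\TT F(r)-rx)$, with $r$ in the same interval, and let $\varrho(x)$ be the maximiser. Thus $\varrho=-(N^*)'$, and $\varrho(\e F'(r)\TT)=r$. Put $\beta=\log((1-\varrho)/\varrho)$. Write a tilde for convolution with $R_\TT^{-1}\varphi(\cdot/R_\TT)$, and let $\beta_y=\int_{y-1}^y\tilde\beta$. Define $\nu$ by
$$-\log\nu(\eta)=\sum_{-X<y\le X}\big[\beta_y\eta_y+\log(1+e^{-\beta_y})\big].$$
This is a product measure on the sites in $(-X,X]$.

Apply Jensen's inequality to the second term, and move the convolution in the first term from $\beta$ to $\eta$. On $\mathcal G$ both $\beta$ and $\eta$ are constant within distance $X/3$ of $\pm X$, so the boundary errors are $o(1)$. With $N=N(\TT,\cdot)$ and ${\rm ent}(r)=-r\log r-(1-r)\log(1-r)$ the result is
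$$-\log\nu(\eta(\TT))\le\int_{-X}^X\big[\beta\,(N^*-\tilde N)'+{\rm ent}(\varrho)\big]\dd x+o(1).$$
The integral of the second term is at most
$$-\e\TT\int_0^1{\rm ent}\cdot F''\,\dd r+o(1)=\e\TT\int_0^1\frac F\chi\,\dd r+o(1)=\alpha\TT+o(1).$$
Integrate the first term by parts. At $\pm X$ one has $|\tilde N-N^*|\le C\e$, and at $x=\e F'(r)\TT$ one has $\tilde N-N^*=A^r(\TT)$. Therefore
\begin{equation}\label{HA}
\mathcal H\le\int A^r(\TT)\,\mu(\dd r)+o(1)\qquad\mbox{on }\mathcal G.
\end{equation}

\noindent{\it Step 2: the drift of $A^r$.}
The drift of $N(\tau,x)$ at an integer $x$ is $\omega_x-\omega_{x+1}+\e b_x(\eta_x-\eta_{x+1})^2$. Also $\partial_\tau\psi^r=-\partial_x[(\e F'(r)+\xi/2R)\psi^r]$. Let $\psi_x$ be the weight of $N(\tau,x)$ in $A^r$. Then $\sum_x\psi_x=1$, and $\psi_x$ is comparable to $\psi^r(\tau,y)$ for $|y-x|\le R$. After summation by parts the drift of $A^r$ is
$$\sum_x\big[\e\psi_xV_x+\pi_x(\omega_x-\Phi(r))+\pi_x'(\eta_x-r)\big],\qquad|\pi_x|+|\pi'_x|\le C(1+|\xi|)\psi_x/R,$$
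where $V=b(\eta_0-\eta_1)^2-F(r)-F'(r)(\eta_0-r)$. By (\ref{concave}), $\bar V(r+z)\le-c_1z^2$ with $c_1>0$. Relabel the sites by a fixed shift, so that all local functions depend on $\eta_1,\dots,\eta_m$.

Use $r$ as the reference density and put
$$L=m+\Big\lfloor\frac{R\sqrt{\chi(r)+\e^2}}{|\log\e|}\Big\rfloor,\qquad
Q=z_L^2+\frac1{L^2}\sum_{\ell=m}^L\ell z_\ell^2,\qquad e=\frac{\chi(r)}L+\frac{|\log\e|}{L^2}.$$
Since $\chi(r+z)\le\chi(r)+|z|$, Lemma \ref{can}(a) gives
$$V^{[L]}\le-\tfrac12c_1z_L^2+Ce,\qquad z_\ell^2\le2U^{\ell,2}+C\big(\chi(r)/\ell+\ell^{-2}\big),\qquad U^{L,2}\le z_L^2 .$$
Use Lemma \ref{can}(c) to replace $V$ by $V^{[L]}$ and each $U^{\ell,2}$ by $U^{L,2}$. With $c_2=c_1/8$ this shows that $V+c_2Q$ is at most $Ce$ plus a sum over $\ell\in[m,L]$ of flows on $\ell$ sites of size $C\ell^{-1}(|z_\ell|+\ell^{-1})$.

In the same way, $\omega-\Phi(r)$ and $\eta_0-r$ equal $O(|z_L|+L^{-1})$ plus such a sum of flows, of sizes $C\ell^{-1}$. Furthermore
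$$C(|\pi_x|+|\pi_x'|)(|z_{L,x}|+L^{-1})\le\tfrac12c_2\,\e\psi_x(z_{L,x}^2+L^{-2})+C'(1+|\xi|)^2\psi_x/(\e R^2).$$
Put $\mathcal Q^r=\e\sum_x\psi_xQ_x$ and $e^r=\e e+1/(\e R^2)$. Then the drift of $A^r$ is at most
\begin{equation}\label{drift}
\sum_yG^r_y\,(\eta_y-\eta_{y+1})-\tfrac12c_2\mathcal Q^r+Ce^r,
\end{equation}
where $G^r$ is admissible and
$$|G_y^r|\le C\e\psi_y\sum_{\ell=m}^L\frac1\ell\sum_{y-\ell<x<y}\big(|z_{\ell,x}|+\ell^{-1}\big)+CL(1+|\xi|)\psi_y/R .$$
By Cauchy-Schwarz, $|G_y^r|^2\le C|\log\e|\,\e L^2\psi_y\,Y_y^r$, where
$$Y_y^r=\frac{\e\psi_y}{L^2}\sum_{\ell=m}^L\sum_{y-\ell<x<y}\big(z_{\ell,x}^2+\ell^{-2}\big)+\frac{(1+|\xi|)^2\psi_y}{\e R^2},\qquad
\sum_yY_y^r\le C(\mathcal Q^r+e^r).$$

\noindent{\it Step 3: integration over the fan.}
One has $\psi_y\le C/R$, and (\ref{concave}) gives $\int\psi_y\,\dd r\le C/(\e\tau)$. Together these give $\int\psi_y\,\dd r\le C/(\e R^2)$. Hence, by the choice of $L$,
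$$\int\e L^2\psi_y\,\mu(\dd r)\le C|\log\e|^{-2}.$$
So the admissible field $G=\int G^r\mu(\dd r)$ satisfies
$$\sum_yG_y^2\le C|\log\e|^{-1}\int(\mathcal Q^r+e^r)\,\mu(\dd r).$$
Integrate (\ref{drift}) over $\tau$ and $r$, and apply Lemma \ref{fk} to $G$. For small $\e$, the part of $C_0\|G\|_2^2$ that contains $\mathcal Q^r$ is absorbed by the negative term in (\ref{drift}).

It remains to collect the other terms. One has $e^r\lesssim\e/R+1/(\e R^2)$, so $\int_0^\TT e^r\dd\tau\lesssim\e^{-1}$. Next, $A^r(0)\le C\e^{-1}$. Finally, the martingale part of $\int A^r\mu(\dd r)$ has variance $\lesssim\int_0^\TT R^{-1}\dd\tau\le C\e^{-2}$. So (\ref{HA}) yields $\mathcal H\le\frac12\mathcal H+C|\log\e|^C\e^{-1}$ whp, as required.\eop

\noindent{\bf Proof of Proposition \ref{hydro}.}
Since $\fS$ is a contraction, it suffices to treat $s\in[s',s'+1]$. Let $\ell=\lceil\e^{-1/6}\rceil$, let $n^\ell(s,\xi)$ be the average of $n(s,\cdot)$ over $[\xi,\xi+\e\ell]$, and put $\varrho^\ell=-\partial_\xi n^\ell$. Then $|n^\ell-n|\le\e\ell$.

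The drift of $n^\ell$ is $-\partial_\xi\tilde\Phi+\tilde F$. Here $\tilde\Phi$ and $\tilde F$ are averages of the translates of $\omega$ and of $b(\eta_0-\eta_1)^2$ over the corresponding block, with weights $1/\ell$ except at a bounded number of sites. Thus
$$e:=|\tilde\Phi-\Phi(\varrho^\ell)|^2+|\tilde F-F(\varrho^\ell)|^2\le CE_{\lfloor\xi/\e\rfloor}+C\ell^{-2}.$$
The function $E$ is the same expression, formed with $S_\ell/\ell$ and with the translates supported in $\{1,\dots,\ell\}$. Expanding the squares and using Lemma \ref{can}(a) shows that $E^{[\ell]}\le C/\ell$.

Let $\phi(\xi)=e^{-|\xi-\xi_0|}$. By Lemma \ref{can}(b), the contribution of $E-E^{[\ell]}$ to $\int_{s'}^{s'+1}\!\int\phi e$ is $I(G)$ for a field with $\|G\|_2\le C\e^{3/2}\ell^4$. So Proposition \ref{ibp} gives
\begin{equation}\label{oneblock}
\int_{s'}^{s'+1}\!\!\int\phi\,e\,\dd\xi\,\dd s\le C\e^{1/6}.
\end{equation}

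Let $\fn=\fS_{s-s'}n^\ell(s')$, $\varrho=-\partial_\xi\fn$ and $f=n^\ell-\fn$. The function $f$ is $1$-Lipschitz, with $\partial_\xi f=\varrho-\varrho^\ell$. A jump changes $n^\ell$ by at most $\e/\ell$ on an interval of length $O(\e\ell)$, and there are $O(\e^{-3})$ jumps per unit of length and time. Hence $\mathcal Q=\int\phi f^2$ has drift
$$2\int\partial_\xi(\phi f)\big(\tilde\Phi-\Phi(\varrho)\big)+2\int\phi f\big(\tilde F-F(\varrho)\big)+O(1/\ell)\le C\mathcal Q+C\int\phi e+C/\ell .$$
The inequality uses $\partial_\xi f\,(\Phi(\varrho^\ell)-\Phi(\varrho))\le-(\min\Phi')(\partial_\xi f)^2$ to absorb all other terms containing $\partial_\xi f$.

Until $\mathcal Q$ exceeds $1$, its martingale part has bracket $O(\e)$ and jumps $O(\e^2)$. By the exponential martingale inequality it stays below $\e^{1/6}$, except with probability $2\exp(-C^{-1}\e^{-2/3})$. Gronwall's lemma and (\ref{oneblock}) now give $\mathcal Q\le C\e^{1/6}$. As $f$ is Lipschitz, $|f(\xi_0)|\le C\e^{1/18}$.

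Whp this holds for all $s'$ and all $\xi_0\in\e\NZ$ with $|\xi_0|\le\e^{-5}$. For larger $|\xi_0|$, the weight $\phi$ is exponentially small wherever jumps occur on $\mathcal G$, and $e$ vanishes away from that region. Whp there are only polynomially many jumps. Then (\ref{oneblock}) and the martingale bound hold for all these $\xi_0$ as well.\eop

\noindent{\bf Proof of Lemma \ref{ch}.}
An exchange across $(x,x+1)$ changes $Z_x$ and no other $Z_y$. This gives the statements about $M_x$. The drift of $Z_0$ is
$$Y=\gamma Z_0+Z_0\big[c+\e b(\eta_0-\eta_1)\big]\big(e^{-\theta(\eta_0-\eta_1)}-1\big).$$

By (\ref{grad}), every expression below can be written as $Z_{-j}V_{-j}$, where $j$ is a fixed large integer and $V$ depends on $\eta_1,\dots,\eta_m$. Define its {\it symbol} to be $(1+\vartheta z)^{-j}\bar V(\rho_-+z)$. The symbol does not depend on $j$, and a translation by one site multiplies it by $1+\vartheta z=:e^{\mathsf k}$. The symbol of $Z_0$ times a local function is the mean of that function under $\ee_{r^+,r}$. Here $r=\rho_-+z$ and $r^+(1-r)=e^\theta r(1-r^+)$.

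Under $\ee_{r^+,r}$ the two terms of $Y$ containing $c$ cancel. Since $r^+-r=(e^\theta-1)r(1-r^+)$, identity (\ref{twodens}) shows that the symbol of $Y$ is
$$\hat Y=\gamma-2\e\big(\Psi(r^+)-\Psi(r)\big).$$
Let $\mathsf r(y)=e^y/(1+e^y)$, and write $r=\mathsf r(y-\theta/2)$, so that $r^+=\mathsf r(y+\theta/2)$. Then
\begin{equation}\label{sym}
\hat Y=\gamma-\e\int_{y-\theta/2}^{y+\theta/2}F(\mathsf r(y'))\,\dd y',\qquad
\mathsf k=\int_{y-\theta/2}^{y+\theta/2}\mathsf r(y')\,\dd y'-\mathsf a,
\end{equation}
and both vanish when $\mathsf r(y)=\rho$. Up to errors $O(\e^2)$ in $C^3$, one therefore has $\hat Y/(\e\theta)=F(\rho)-F(\mathsf r(y))$ and $\mathsf k/\theta=\mathsf r(y)-\rho$. It follows that $\hat Y=-v_\e\mathsf k+D_\e\mathsf k^2+O(z^3)$, with
$$v_\e=v+O(\e^3),\qquad D_\e=-F''(\rho)/(2\lambda)+O(\e^2)=D+O(\e^2).$$
The symbols of $Z_1-2Z_0+Z_{-1}$ and $(Z_1-Z_{-1})/2$ are $2\cosh\mathsf k-2$ and $\sinh\mathsf k$. So
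$$Y'=Y-D_\e(Z_1-2Z_0+Z_{-1})+v_\e(Z_1-Z_{-1})/2$$
has symbol $O(z^3)$.

Now define $V^{(2)}$ by $V^{(2)}_{-j}=\lambda[\omega_0-\Phi(\rho_-)-\Phi'(\rho_-)(\eta_0-\rho_-)]$. It has order $2$. Pointwise, up to errors $O(\e^2)Z_0$, one has $Y=\theta Z_0(\omega_1-\omega_0)$ and $Z_1-2Z_0+Z_{-1}=\theta Z_0(\eta_1-\eta_0)$. Also $\Phi'(\rho_-)=D_\e+O(\e)$. Therefore
$$Y'-\e(ZV^{(2)})_{1-j}+\e(ZV^{(2)})_{-j}$$
is $O(\e^2)Z_0$ pointwise. Its symbol is $O(z^3)+\vartheta z\,O(z^2)$. So it equals $\e^2(ZV^{(3)})_{-j}$ with $V^{(3)}$ of order $3$.\eop

\noindent{\bf Proof of Proposition \ref{bg}.}
The reference density is now $\rho_-$, and all norms are taken over $J\times\NZ$. Put
$$W=wZ,\qquad s=\e^2\Theta,\qquad L=\lceil\e^{-1-\kappa}\rceil,\qquad\delta=\e^{-\kappa}s^{-3/4}.$$
Since $\e^{-8\kappa}\le s\le C\e^{-2}$,
\begin{equation}\label{small}
L^{-1}+\delta\le C\e^\kappa s^{-1/2}.
\end{equation}
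By (\ref{apriori}), $\|W\|_1\le\Theta$, $\|W\|_\infty\le\Theta^{-1/2}$ and $\|W\|_2\le\Theta^{1/4}$.

The weight $Z_x$ is unchanged by exchanges within $(x,\infty)$. So, if $\mathcal F$ is a flow on $\ell$ sites of size at most $g$, then $\int_J\sum_x\psi_xZ_x\mathcal F_x$ equals $I(G)$ for an admissible field with $\|G\|_2\le\ell\|Wg\|_2$. Proposition \ref{ibp} gives
\begin{equation}\label{flow}
\Big|\int_J\sum_x\psi_xZ_x\mathcal F_x\Big|\lesssim\e^{-1/2}\,\ell\,\|Wg\|_2 .
\end{equation}
The additive term $\e^{100}$ is negligible below and is omitted.

\smallskip\noindent{\it Step 1: summation by parts.}
Let $3\le k\le m\le\ell\le L$ and $U=U^{\ell-1,k-1}$. By Lemma \ref{can}(d), $U^{\ell,k}$ differs from $(\eta_1-\rho_-)U_1$ by a flow of size $C\hat z_\ell^{k-1}$. By (\ref{grad}),
$$\sum_x\psi_xZ_x(\eta_{x+1}-\rho_-)U_{x+1}=-\frac1\vartheta\sum_xZ_x\big[\psi_x(U_{x+1}-U_x)+(\psi_x-\psi_{x-1})U_x\big].$$
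Here $\vartheta$ is comparable to $\e$, $|U|\le C\hat z_\ell^{k-1}$, and $U_1-U_0$ is a flow of size $C\hat z_\ell^{k-2}/\ell$. So (\ref{flow}) gives
\begin{equation}\label{parts}
\Big|\int_J\sum_x\psi_xZ_xU_x^{\ell,k}\Big|\lesssim\e^{-1/2}\ell\,\|W\hat z_\ell^{k-1}\|_2+\e^{-3/2}\|W\hat z_\ell^{k-2}\|_2+s^{-1/2}\|W\hat z_\ell^{k-1}\|_1 .
\end{equation}

\noindent{\it Step 2: the quartic bound.}
Let $Q=\|W\hat z_\ell^4\|_1$. Lemma \ref{can}(a) gives $\hat z_\ell^4\le C(U^{\ell,4}+\ell^{-2})$. Apply (\ref{parts}) with $k=4$ and $\psi=w$. Note that $\hat z_\ell\le2$, $\|W\hat z_\ell^2\|_2\le\Theta^{-1/4}Q^{1/2}$ and $\|W\hat z_\ell^3\|_1\le\Theta^{1/4}Q^{3/4}$. Hence
$$Q\lesssim\Theta\ell^{-2}+\e^{-1/2}L\,\Theta^{-1/4}Q^{1/2}+s^{-1/2}\Theta^{1/4}Q^{3/4}.$$
Since $\e^{-1}L^2\Theta^{-1/2}\le C\Theta\delta^2$ and $s^{-1}\le\delta$, this means $Q\lesssim\Theta(\ell^{-1}+\delta)^2$. By H\"older's inequality,
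\begin{equation}\label{norms}
\|W\hat z_\ell^2\|_1\lesssim\Theta(\ell^{-1}+\delta),\quad
\|W\hat z_\ell^2\|_2\lesssim\Theta^{1/4}(\ell^{-1}+\delta),\quad
\|W\hat z_\ell\|_2\lesssim\Theta^{1/4}(\ell^{-1}+\delta)^{1/2}.
\end{equation}

\noindent{\it Step 3: conclusion.}
By Lemma \ref{can}(c) and (\ref{flow}), replacing $V$ by $V^{[L]}$ costs
$$\lesssim\e^{-1/2}\sum_{\ell=m}^L\big\|W(|z_\ell|^{i-1}+\ell^{-1})\big\|_2 .$$
Note that $\e^{-1/2}\Theta^{1/4}=\e^{-1}s^{1/4}$.

For $i\le2$ this cost is $\lesssim\e^{-1}s^{1/4}L\le C\Theta\delta$. Also $|V^{[L]}|\le C\hat z_L^i$, which contributes $\lesssim\Theta(L^{-1}+\delta)^{i/2}$. The claim follows from (\ref{small}).

For $i=3$ the cost is $\lesssim\e^{-1}s^{1/4}L(L^{-1}+\delta)\le C\e^{-2}s^{-1/4}\le C\e^{-2+2\kappa}$. The function $V^{[L]}$ is a bounded linear combination of the $U^{L,k}$ with $k\ge3$. By (\ref{norms}) and (\ref{small}), the three terms of (\ref{parts}) with $\ell=L$ are $\lesssim\e^{-2+2\kappa}$, $\e^{-2+\kappa/2}$ and $\e^{-2+\kappa}$. This is the claim, since $\Theta/s=\e^{-2}$.\eop

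\noindent{\bf Proof of Theorem \ref{main}.}
Put $s_0=\lceil\e^{-12\kappa}\rceil$, $\tau_0=\e^{-2}s_0$ and $K=\e^{-\kappa/20}$. Then $s_0\e^{1/18}\to0$ and $\tau_1/\tau_0\le\e^{4\kappa}$.

Expand $\mathsf a$ and $\gamma$ to third order in $\theta$ by means of (\ref{sym}), and use $(F\circ\mathsf r)''=F''\chi^2+F'\mathsf r''$. For $\tau\le\TT$ this gives
\begin{equation}\label{logZ}
\log Z_x=\log\frac\e{\fm_\rho}-\theta\big[N+\rho x-\e F(\rho)\tau\big]-\frac{\Gamma^4}{48D}\,\e^4\tau+O\big(\e^3|x-v\tau|+\e^2\big).
\end{equation}
So it suffices to show that $\ZZ_\e(t,u)=\e^{-2}Z_x(\tau)$ converges to $\ZZ$, where $\tau=\e^{-4}t$ and $x=\lfloor v\tau+\e^{-2}u\rfloor$. From $N\ge x^-$ one has the deterministic bound
\begin{equation}\label{far}
Z_x(\tau)\le\exp(C\e^2\tau-\e|x|/C).
\end{equation}

\noindent{\it Step 1: consequences of Proposition \ref{hydro}.}
By Proposition \ref{hydro} and (\ref{logZ}), whp $Z_x(\tau_0)=(\e/\fm_\rho)\,e^{g(s_0,\e x)+o(1)}$ uniformly in $|x|\le\e^{-2}$. Both $Z_x(\tau_0)$ and $e^{g(s_0,\e x)}$ obey a bound of the form (\ref{far}). So Lemma \ref{pdelem}(ii) shows that whp
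\begin{equation}\label{init}
\sup_xZ_x(\tau_0)\le C\tau_0^{-1/2},\qquad\sum_xZ_x(\tau_0)=1+o(1),\qquad\sum_{|x|>Cs_0/\e}Z_x(\tau_0)=o(1).
\end{equation}
For $\tau\ge\tau_0$ take $s'=\lfloor\e^2\tau\rfloor-s_0$ in Proposition \ref{hydro}, and use Lemma \ref{pdelem}(i). Whp, uniformly in $\tau\in[\tau_0,\TT]$ and $x,d\in\NZ$,
\begin{equation}\label{convex}
Z_x^2\le Z_{x+d}Z_{x-d}\exp\big(Cd^2/\tau_0+o(1)\big).
\end{equation}
Define $\bar Z(\tau,x)=\sum_yp_{\tau_1}(x-y)Z_y(\tau)$. Since $\tau_1/\tau_0\to0$, inequality (\ref{convex}) and the inequality between the arithmetic and geometric means give
\begin{equation}\label{upper}
Z_x(\tau)\le(1+o(1))\,\bar Z(\tau,x).
\end{equation}

\noindent{\it Step 2: the mild equation.}
For a smooth function $\psi(\sigma,y)$, Lemma \ref{ch} gives
\begin{equation}\label{weak}
\dd\sum_y\psi Z_y=\sum_y(\partial_\sigma\psi+D\partial_y^2\psi+v\partial_y\psi)Z_y\,\dd\sigma+\sum_y\psi\,\dd M_y+\dd\mathcal E .
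\end{equation}
The term $\mathcal E$ collects the contributions of $V^{(2)},V^{(3)}$ and the discretisation error.

Let $J,\Theta,w$ be as in Proposition \ref{bg}, and suppose that $|\partial_y^k\psi|\le C\Theta^{-k/2}w$ for $k\le4$. The discretisation error is then at most $C\e\Theta^{-1}\sum_ywZ_y$ per unit time. Apply Proposition \ref{bg} with $i=3$ to $\psi$, and with $i=2$ to $\Theta^{1/2}$ times its discrete gradient. If (\ref{apriori}) holds for $w/A$, where $A$ is a deterministic number, then
\begin{equation}\label{err}
|\mathcal E(J)|\lesssim A\,\e^{\kappa/2}.
\end{equation}

Given $\tau\ge\tau_0$ and $x$, put $\bar\sigma=\tau_1+\tau-\sigma$ and $\psi^{\tau,x}(\sigma,y)=p_{\bar\sigma}(x-y-v(\tau-\sigma))$. For this choice the first term in (\ref{weak}) vanishes. Integrating over $[\tau_0,\tau]$ gives
\begin{equation}\label{mild}
\bar Z(\tau,x)=P(\tau,x)+\mathcal M(\tau,x)+\mathcal E(\tau,x),
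\end{equation}
where $P(\tau,x)=\sum_y\psi^{\tau,x}(\tau_0,y)Z_y(\tau_0)$. By (\ref{init}), $P\le C\tau^{-1/2}$ and $\sum_xP\le C$. Also $\e^{-2}P\to p_t(u)$ locally uniformly in the macroscopic variables.

Let $\zeta$ be the first time $\tau\in[\tau_0,\TT]$ at which one of the following fails for some $x\in\NZ$:
\begin{equation}\label{stop}
\sum_yZ_y\le K^2,\qquad Z_x\le K\tau^{-1/2},\qquad Z_x\le2\bar Z(\tau,x),\qquad|\mathcal E(\tau,x)|\le\e^{\kappa/4}\tau^{-1/2}.
\end{equation}
Put $\zeta=\TT$ if there is no such time, and $\zeta=\tau_0$ if (\ref{init}) fails. From now on the stochastic integral $\mathcal M$ is stopped at $\zeta$, so (\ref{mild}) holds for $\tau\le\zeta$.

Split $[\tau_0,\tau]$ into $O(|\log\e|)$ intervals, each of length at most some $\Theta\ge\tau_1$ and such that $\min(\sigma,\bar\sigma)\in[\Theta,2\Theta]$ on it. Take
$$w=\bar\sigma^{-1/2}\exp\big(-|x-y-v(\tau-\sigma)|/\sqrt{\bar\sigma}\big).$$
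Since $\max(\sigma,\bar\sigma)\ge\tau/2$, the first two bounds in (\ref{stop}) allow $A=CK^2\tau^{-1/2}$ when $\tau\le\zeta$. So whp
\begin{equation}\label{errx}
|\mathcal E(\tau,x)|\lesssim\e^{2\kappa/5}\tau^{-1/2}\qquad\mbox{for all }\tau\le\zeta,\ x\in\NZ.
\end{equation}
Indeed, (\ref{err}) gives this for $\tau$ in a grid of mesh $\e^{30}$ and $|x|\le X$. Up to $\zeta$, the function $\mathcal E$ is Lipschitz in $\tau$ with constant at most $\e^{-10}$. For $|x|>X$ it is negligible by (\ref{far}). In the same way, the error for $\psi=w=1$ is $\lesssim\e^{2\kappa/5}$ up to $\zeta$.

\smallskip\noindent{\it Step 3: moments.}
Fix $q\ge2$ and put $f(\tau)=\sup_x\|\mathcal M(\tau,x)\|_{L^q(\pp)}^2$, which is bounded because of the stopping. The jumps of the martingale defining $\mathcal M$ are at most $C\e K(\tau\tau_1)^{-1/2}$. Its bracket is at most $C\e^2\int_{\tau_0}^{\tau\wedge\zeta}\sum_y\psi^2Z_y^2\,\dd\sigma$, with $\psi=\psi^{\tau,x}$. For $\sigma<\zeta$,
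$$Z_y(\sigma)\le2P(\sigma,y)+2|\mathcal M(\sigma,y)|+2\e^{\kappa/4}\sigma^{-1/2}.$$
Moreover,
$$\sum_y\psi^2\le C\bar\sigma^{-1/2},\qquad\sum_y\psi^2P^2\le C\min(\bar\sigma^{-1}\sigma^{-1/2},\bar\sigma^{-1/2}\sigma^{-1}).$$
The Burkholder-Davis-Gundy and Minkowski inequalities, together with $\e^{\kappa/2}|\log\e|\to0$, give
$$f(\tau)\le C_q\e^2\tau^{-1/2}+C_q\e^2\int_{\tau_0}^\tau(\tau-\sigma)^{-1/2}f(\sigma)\,\dd\sigma .$$
Since $\e^2\sqrt\TT=\sqrt T$, iteration yields
\begin{equation}\label{mom}
f(\tau)\le C_q\,\e^2\tau^{-1/2}\le C_q'\,\tau^{-1}.
\end{equation}

\noindent{\it Step 4: $\zeta=\TT$ whp.}
It is enough to show that whp all four bounds in (\ref{stop}) hold at time $\zeta$ with room to spare. For the last two this is (\ref{upper}) and (\ref{errx}).

Up to $\zeta$, the martingale part of $\sum_yZ_y$ has bracket at most $C\e^2K^3\sqrt\TT=O(K^3)$. By Doob's inequality the total mass stays below $K^2/2$ whp.

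By (\ref{mom}) with $q$ large, whp $|\mathcal M|\le K\tau^{-1/2}/10$ at all grid times and all $|x|\le X$. Hence $Z_x\le K\tau^{-1/2}/2$ at the grid times before $\zeta$, where (\ref{far}) covers $|x|>X$. Whp no grid interval contains two jumps, because the total jump rate on $\mathcal G$ is $O(X)$. So $Z_x$ changes by a factor $1+O(\e)$ within a grid interval, and the second bound holds at $\zeta$ with $2K/3$ in place of $K$.

\smallskip\noindent{\it Step 5: tightness.}
Repeat the estimate of Step 3 for the difference of two kernels $\psi^{\tau,x}$. Use (\ref{mom}) and the usual $L^2$ bounds on increments of the heat kernel \cite{W}. On compact subsets of $(0,T]\times\NR$, the increments of $\e^{-2}\mathcal M$ then have $L^q$-norm at most
$$C_q\big(|t-t'|^{1/4}+|u-u'|^{1/2}+\e\big).$$
Apply Kolmogorov's criterion on a grid of polynomially small mesh. Within a cell, whp $\bar Z$ changes by a factor $1+o(1)$. With (\ref{mild}) and (\ref{errx}) it follows that $\e^{-2}\bar Z$ is tight for locally uniform convergence, and that its limits are continuous.

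Next, $\e^{-2}(Z-\bar Z)\to0$ locally uniformly in probability. One direction is (\ref{upper}). For the other, the Gaussian tails and (\ref{stop}) show that there is a site $x'$ with $|x'-x|\le\sqrt{\tau_1}\,|\log\e|$ and $Z_{x'}\ge\bar Z(\tau,x)-o(\e^2)$. By (\ref{upper}) and equicontinuity, $Z_{2x'-x}\le\bar Z(\tau,x)+o(\e^2)$. By (\ref{convex}), $Z_{x'}^2\le(1+o(1))Z_xZ_{2x'-x}$. Together these give $Z_x\ge\bar Z(\tau,x)-o(\e^2)$.

So $\ZZ_\e$ is tight. By (\ref{mom}), every limit point $\ZZ_0$ satisfies $\sup_u\ee(\ZZ_0(t,u)-p_t(u))^2\le Ct^{-1/2}$.

\smallskip\noindent{\it Step 6: identification.}
Let $\phi\in C_c^\infty(\NR)$ and $t_1>0$. Use (\ref{weak}) with $\psi=\phi(\e^2(y-v\sigma))$, $w=\exp(-\e^2|y-v\sigma|)$ and $\Theta$ of order $\e^{-4}$. By (\ref{err}) the error tends to zero.

The bracket is given by Lemma \ref{ch}. Apply Proposition \ref{bg} with $i=1$ to a translate of $c(\eta_0-\eta_1)^2-2\chi(\rho_-)\Phi'(\rho_-)$. It shows that $\ZZ_\e$ times this function tends to zero weakly in $(t,u)$. Since $\ZZ_\e$ is asymptotically equicontinuous, this remains true after multiplication by $\phi^2\ZZ_\e$.

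The moment bounds give uniform integrability for the stopped processes. Hence
$$\int\phi\,\ZZ_0(t)\,\dd u-\int\phi\,\ZZ_0(t_1)\,\dd u-D\int_{t_1}^t\!\int\phi''\ZZ_0\,\dd u\,\dd t',\qquad t\ge t_1,$$
is a continuous martingale with bracket $\Gamma^2\int_{t_1}^t\!\int\phi^2\ZZ_0^2$. By martingale representation, as in \cite[Section 4]{BG}, there is a Brownian sheet on an extended space such that, for all $0<t_1<t$,
$$\ZZ_0(t,u)=\big(p_{t-t_1}*\ZZ_0(t_1)\big)(u)+\Gamma\int_{t_1}^t\!\int p_{t-t'}(u-u')\ZZ_0(t',u')\,B(\dd t',\dd u').$$

Finally, integrate (\ref{weak}) with $\psi=\psi^{\tau,x}$ over $[\tau_0,\e^{-4}t_1]$ only. The bounds of Steps 2 and 3 and Fatou's lemma give, for $t_1\le t/2$,
$$\ee\big((p_{t-t_1}*\ZZ_0(t_1))(u)-p_t(u)\big)^2\le C_t\sqrt{t_1}.$$
Letting $t_1\downarrow0$ shows that $\ZZ_0$ solves (\ref{she}). So $\ZZ_0$ has the law of $\ZZ$. Since $\ZZ$ is continuous and strictly positive, the logarithms converge as well. As $T$ was arbitrary, (\ref{logZ}) completes the proof.\eop

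\section{Appendix}

The first lemma uses the notation introduced at the start of Section \ref{proofs}. Its constants are uniform in the reference density $r$.

\begin{lemma}\label{can}
Let $V$ be a bounded function of $\eta_1,\dots,\eta_m$ with $\bar V(r+z)=\sum_ka_kz^k$, and let $\ell\ge m$.
\begin{itemize}
\item[(a)] One has $V^{[\ell]}=\sum_ka_kU^{\ell,k}$, $U^{\ell,1}=z_\ell$ and $U^{\ell,2}=z_\ell^2-\chi(r+z_\ell)/(\ell-1)$. For $2\le k\le m$,
$$|U^{\ell,k}-z_\ell^k|\le C\ell^{-1}\min\big(\chi(r+z_\ell),\hat z_\ell^{k-2}\big).$$
\item[(b)] For any function $E$ of $\eta_1,\dots,\eta_\ell$, the difference $E-E^{[\ell]}$ is a flow of size at most $C\ell^3\|E\|_\infty$.
\item[(c)] Let $a_k=0$ for $k<i$, where $i\in\{1,2,3\}$. Then $V-V^{[m]}$ (for $\ell=m$) and $V^{[\ell-1]}-V^{[\ell]}$ (for $\ell>m$) are flows on $\ell$ sites of size at most $C\ell^{-1}(|z_\ell|^{i-1}+\ell^{-1})$.
\item[(d)] Let $2\le k\le m$ and $U=U^{\ell-1,k-1}$. Then $(\eta_1-r)U_1-U^{\ell,k}$ and $U_1-U_0$ are flows on $\ell$ sites, of sizes at most $C\hat z_\ell^{k-1}$ and $C\hat z_\ell^{k-2}/\ell$.
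\end{itemize}
\end{lemma}
{\it Proof}. (a) The first identity follows by expanding $V$ in products of the variables $\eta_x-r$. With $a=S_\ell/\ell$, the permutation average of $\eta_1\cdots\eta_k$ is
$$\prod_{j=0}^{k-1}\Big(a-\frac{j(1-a)}{\ell-j}\Big)=a^k+O(\chi(a)/\ell).$$
This gives the formula for $U^{\ell,2}$ and the first bound. For the second bound, write the sum over distinct indices that defines $U^{\ell,k}$ as an unrestricted sum corrected by the terms with coincidences. A term with $j\le k-2$ unmatched indices is at most $(\ell|z_\ell|)^j\ell^{(k-j)/2}$. Now divide by $\ell(\ell-1)\cdots(\ell-k+1)$.

(b) Let $\mathcal S$ be the generator of symmetric simple exclusion on $\{1,\dots,\ell\}$. Its spectral gap is at least $C^{-1}\ell^{-2}$ for every particle number, see \cite{KL}. So
$$\|e^{t\mathcal S}(E-E^{[\ell]})\|_\infty\le2\min\big(1,2^{\ell/2}e^{-t/C\ell^2}\big)\|E\|_\infty .$$
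Integrating in $t$ gives $E-E^{[\ell]}=-\mathcal Sf$ with $\|f\|_\infty\le C\ell^3\|E\|_\infty$. Take $g_y=(f(\eta)-f(\eta^{y,y+1}))(\eta_y-\eta_{y+1})$.

(c) The case $\ell=m$ follows from (b). For $\ell>m$ write $V^{[\ell-1]}=f(S_{\ell-1})$. Given $S_\ell$, this is an affine function of $\eta_\ell$ with mean $V^{[\ell]}$. Hence
$$V^{[\ell-1]}-V^{[\ell]}=\big(f(S_\ell)-f(S_\ell-1)\big)\sum_{y=1}^{\ell-1}\frac y\ell\,(\eta_y-\eta_{y+1}),$$
where the right-hand side is zero if $S_\ell\in\{0,\ell\}$. Changing one site from $0$ to $1$ changes $U^{\ell-1,k}$ by $k/(\ell-1)$ times the function $U^{\ell-2,k-1}$ of the other sites. Now use (a).

(d) Write $U=f(S_{\ell-1})$. Given $S_\ell$, the function $(\eta_1-r)U_1=(\eta_1-r)f(S_\ell-\eta_1)$ is affine in $\eta_1$. Its mean is $U^{\ell,k}$ and its slope is $O(\hat z_\ell^{k-1})$ by (a). Also $\eta_1-S_\ell/\ell=\sum_{y<\ell}(1-y/\ell)(\eta_y-\eta_{y+1})$. Finally $U_1-U_0=(f(S_\ell)-f(S_\ell-1))(\eta_\ell-\eta_1)$, and the first factor is estimated as in (c).\eop

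\noindent{\bf Proof of Lemma \ref{pdelem}.}
(i) The function $f=\partial_\xi\Phi(\varrho)$ satisfies
$$\partial_sf=\partial_\xi\big(\Phi'(\varrho)\partial_\xi f\big)-F'(\varrho)\partial_\xi f-\frac{F''(\varrho)}{\Phi'(\varrho)}f^2 .$$
By (\ref{concave}), $-C/s$ is a subsolution for $C$ large. The maximum principle gives $f\ge-C/s$, first for smooth data and then in general by approximation. Hence $\partial_\xi^2\fn=-\partial_\xi\varrho\le C'/s$.

(ii) The functions $0$ and $-\xi$ solve (\ref{pde}), so $\fn\ge\xi^-$. Thus $e^g\le\exp(Cs-|\xi|/C)$, and $\fm(s)$ is finite. Put $z=\varrho-\rho$. Then $\partial_\xi g=\lambda z$ and $\int e^gz=0$. Integration by parts gives
\begin{equation}\label{mprime}
\fm'(s)=-\lambda\int e^g\Big[\lambda z\big(\Phi(\varrho)-\Phi(\rho)\big)+F(\varrho)-F(\rho)-F'(\rho)z\Big]\dd\xi .
\end{equation}
By the choice of $\lambda$ the bracket is $O(|z|^3)$. Another integration by parts and (i) give
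$$\lambda\int e^gz^4=-3\int e^gz^2\,\partial_\xi\varrho\le\frac Cs\int e^gz^2 .$$
By Cauchy-Schwarz, $\int e^gz^4\le Cs^{-2}\fm(s)$. Therefore $|\fm'(s)|\le C\min(1,s^{-3/2})\,\fm(s)$, and $\log\fm(s)$ converges.

Finally, $\partial_\xi^2g\ge-C/s$ implies that $e^{g(s,\xi)}$ is at most a constant times the average of $e^g$ over $[\xi-\sqrt s,\xi+\sqrt s]$. This average is at most $\fm(s)/\sqrt s$.\eop

\begin{thebibliography}{99}
\bibitem{ACQ} G. Amir, I. Corwin, J. Quastel: Probability distribution of the free energy of the continuum directed random polymer in 1+1 dimensions. Comm. Pure Appl. Math. 64 (2011), 466--537.
\bibitem{A} S. Assing: A rigorous equation for the Cole-Hopf solution of the conservative KPZ equation. Stoch. Partial Differ. Equ. Anal. Comput. 1 (2013), 365--388.
\bibitem{BG} L. Bertini, G. Giacomin: Stochastic Burgers and KPZ equations from particle systems. Comm. Math. Phys. 183 (1997), 571--607.
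\bibitem{CST} I. Corwin, H. Shen, L.-C. Tsai: ASEP$(q,j)$ converges to the KPZ equation. Ann. Inst. H. Poincar\'e Probab. Statist. 54 (2018), 995--1012.
\bibitem{DT} A. Dembo, L.-C. Tsai: Weakly asymmetric non-simple exclusion process and the Kardar-Parisi-Zhang equation. Comm. Math. Phys. 341 (2016), 219--261.
\bibitem{G} J. G\"artner: Convergence towards Burgers' equation and propagation of chaos for weakly asymmetric exclusion processes. Stochastic Process. Appl. 27 (1988), 233--260.
\bibitem{GJ} P. Gon\c{c}alves, M. Jara: Nonlinear fluctuations of weakly asymmetric interacting particle systems. Arch. Ration. Mech. Anal. 212 (2014), 597--644. See also arXiv:1003.4478.
\bibitem{GP} M. Gubinelli, N. Perkowski: Energy solutions of KPZ are unique. J. Amer. Math. Soc. 31 (2018), 427--471.
\bibitem{JM} M. Jara, O. Menezes: Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526.
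\bibitem{KL} C. Kipnis, C. Landim: Scaling Limits of Interacting Particle Systems. Springer, 1999.
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'ceva: Linear and Quasilinear Equations of Parabolic Type. Amer. Math. Soc., 1968.
\bibitem{LV} P.-L. Lions, C. Villani: R\'egularit\'e optimale de racines carr\'ees. C. R. Acad. Sci. Paris S\'er. I 321 (1995), 1537--1541.
\bibitem{M} C. Mueller: On the support of solutions to the heat equation with noise. Stochastics Stochastics Rep. 37 (1991), 225--245.
\bibitem{SS} T. Sasamoto, H. Spohn: Exact height distributions for the KPZ equation with narrow wedge initial condition. Nuclear Phys. B 834 (2010), 523--542.
\bibitem{W} J. B. Walsh: An introduction to stochastic partial differential equations. Lecture Notes in Math. 1180, Springer, 1986, 265--439.
\bibitem{Y1} K. Yang: Kardar-Parisi-Zhang equation from long-range exclusion processes. arXiv:2002.05176.
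\bibitem{Y2} K. Yang: Fluctuations for some non-stationary interacting particle systems via Boltzmann-Gibbs principle. arXiv:2204.08456.
\bibitem{Y3} K. Yang: KPZ equation from ASEP plus general speed-change drift. arXiv:2409.10513.
\bibitem{Y4} K. Yang: KPZ equation from a class of nonlinear SPDEs in infinite volume. arXiv:2507.10545.
\bibitem{Y5} K. Yang: Half-space KPZ equation from a class of nonlinear SPDEs. arXiv:2609.40352.
\bibitem{Yau} H.-T. Yau: Relative entropy and hydrodynamics of Ginzburg-Landau models. Lett. Math. Phys. 22 (1991), 63--80.
\end{thebibliography}
\end{document}
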